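\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\del}{\partial}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
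\newcommand{\fu}{\mathfrak{u}}

\title{Differential Embedding Problems over arbitrary fields of constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which torsors underlie proper solutions of a differential embedding problem over a function field with an arbitrary field of constants of characteristic zero. It follows that split problems with connected kernel are always solvable, for instance over $\Q(x)$. We also solve all split differential embedding problems over function fields of curves over large fields, with no condition on the transcendence degree, and over $k((x,t))$. The proofs use weak approximation and formal local Galois groups to reduce to finite embedding problems.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the solvability of differential embedding problems when the constants are not algebraically closed. All fields have characteristic zero. Let $F$ be a differential field with field of constants $K$. A differential embedding problem over $F$ is given by an epimorphism $G\to H$ of linear algebraic groups over $K$ and a Picard-Vessiot ring $R/F$ with group $H$. A proper solution is a Picard-Vessiot ring with group $G$ that contains $R$ equivariantly. The problem is \emph{split} if $G\to H$ has a homomorphic section. The case $H=1$ is the inverse differential Galois problem.

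Bachmayr, Harbater and Hartmann \cite{BHH} solved those split problems over $k((t))(x)$ that come from $k(x)$. Together with Pop \cite{BHHP}, they deduced that all split problems over $K(x)$ are solvable if $K$ is large and has infinite transcendence degree over $\Q$. (A field is \emph{large} if every smooth curve over it with a rational point has infinitely many.) For algebraically closed $K$, Feng and Wibmer \cite{FW} removed the condition on the transcendence degree by means of a specialization theorem. Earlier results for algebraically closed constants include \cite{MS}, \cite{Hart}, \cite{Ob} and \cite{BHHW}.

We consider two types of differential fields $(F,\del)$:
\begin{enumerate}
\item[(I)] $F$ is finitely generated over its field of constants $K$, and $\del\neq0$.
\item[(II)] $F$ is a finite extension of $k((x,t_1,\dots,t_r))=\Frac k[[x,t_1,\dots,t_r]]$ for some $r\geq1$, and $\del=a\cdot\del/\del x$ for some $a\in F^\times$.
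\end{enumerate}
The fields $K$ in (I) and $k$ in (II) are arbitrary.

The spectrum of $R$ is an $H$-torsor over $F$. If a proper solution exists, then this torsor has a \emph{lift} to a $G$-torsor $X$; in other words, its class lies in the image of $H^1(F,G)\to H^1(F,H)$. Moreover, the lift given by a proper solution is \emph{regular}, meaning that $X/G^\circ$ is the spectrum of a field in which $K$ is algebraically closed. Our main theorem says that nothing else is needed (Theorem~\ref{thm main} and Corollary~\ref{cor connected}):

\begin{introthm}\label{A}
Let $F$ be of type {\rm(I)} or {\rm(II)}, and let $(G\to H,R)$ be a differential embedding problem over $F$. For every regular lift $X$ of $\Spec R$, the derivation of $R$ extends to $F[X]$ in such a way that $F[X]$ is a proper solution. In particular, a problem with connected kernel has a proper solution if and only if $\Spec R$ has a lift, and every split problem with connected kernel has a proper solution.
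\end{introthm}

For example, every connected linear algebraic group over $\Q$ is a differential Galois group over $\Q(x)$, and each of its torsors over $\Q(x)$ is the spectrum of a Picard-Vessiot ring.

Whether a lift can be replaced by a regular one is a question in ordinary Galois theory. Using theorems of Pop on large fields, we obtain the following (Theorem~\ref{thm large}):

\begin{introthm}\label{B}
Let $F$ be the function field of a geometrically integral curve over a large field $K$, with a non-zero $K$-derivation, or let $F$ be of type {\rm(II)}. A differential embedding problem $(G\to H,R)$ over $F$ has a proper solution if and only if $\Spec R$ has a lift. In particular, every split differential embedding problem over $F$ has a proper solution.
\end{introthm}

This removes the hypothesis on the transcendence degree from \cite{BHHP}. So $K$ may be, for instance, the field of real algebraic numbers, the field of algebraic $p$-adic numbers, or any pseudo-algebraically closed field. The theorem also allows arbitrary curves and decides the non-split problems. For $F=k((x,t))$ it answers the question, posed in the introduction of \cite{BHH}, whether the theorem of Harbater and Stevenson \cite[Theorem~5.1]{HS} on finite split embedding problems has a differential analog.

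One would like to solve all split problems over $K(x)$ for every $K$. We do not achieve this, but we show that what remains is exactly the corresponding question for finite groups (Theorem~\ref{thm equiv}):

\begin{introthm}\label{Cthm}
Let $K$ be any field of characteristic zero. Every split differential embedding problem over $(K(x),d/dx)$ has a proper solution if and only if every finite split embedding problem over $K(x)$ has a regular solution.
\end{introthm}

That these conditions hold for all $K$ is equivalent to the characteristic zero case of a conjecture of D\`ebes and Deschamps \cite{DD}, which contains the regular inverse Galois problem over $\Q$; see Remark~\ref{rem DD}.

The proof of Theorem~\ref{A} does not use patching. We prescribe the polar parts of a connection at finitely many places at which the given data are trivial, and we choose them so that the local Galois groups generate the identity component of the kernel, however they are conjugated. This strategy is due to Cook, Mitschi and Singer \cite{CMS}. They used it, over algebraically closed constants, to construct equations for groups whose identity component is semisimple with factors of type $A$, $C$, $D$, $E_6$ or $E_7$. Our semisimple and regular nilpotent residues are theirs, and so is the use of a Galois-invariant basis for the approximation. Their restriction on the type comes from the need for an irreducible representation. We instead exclude parabolic subgroups directly, with a polar part modeled on the connection of Frenkel and Gross \cite{FG}. We also treat the unipotent radical and an arbitrary quotient $H$. The field of constants causes no difficulty because the places need not be rational: over a sufficiently large residue field, the kernel becomes split.

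In Section~\ref{sec setup} we construct the places. Section~\ref{sec PV} describes the differential structures on a lift and compares local and global Galois groups. The polar parts are chosen in Section~\ref{sec local}. Theorem~\ref{A} is proved in Section~\ref{sec EP}, and Theorems~\ref{B} and~\ref{Cthm} in Section~\ref{sec finite}.

\section{A differential setup for approximation}\label{sec setup}

Throughout, $F$ is a differential field and $K$ is its field of constants. Recall that $K$ is algebraically closed in $F$ and that $\del$ extends uniquely to algebraic extensions of $F$. We fix algebraic closures $\bar K\subseteq\bar F$, and we write $\Gal_E$ for the absolute Galois group of a field $E$. A Laurent series field $\kappa((u))$ always carries the derivation $d/du$ and the $u$-adic topology.

\begin{Def}
Let $L/F$ be a finite extension and let $\Sigma\subseteq L$ be a finite set. An \emph{expansion} of $(L,\Sigma)$ is a differential embedding $\iota\colon L\hookrightarrow\kappa((u))$, for some field $\kappa$, such that $\iota(F)$ is dense in $\kappa((u))$ and $\iota(\Sigma)\subseteq\kappa[[u]]$. We say that $F$ \emph{has enough expansions} if every such pair $(L,\Sigma)$ has an expansion.
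\end{Def}

An expansion maps the constants of $L$ into $\kappa$. In particular, it makes $\kappa$ an extension of~$K$.

\begin{lem}\label{lem approx}
Suppose that $F$ has enough expansions. For every $(L,\Sigma)$ and every $s\geq 1$ there are expansions $\iota_i\colon L\hookrightarrow\kappa_i((u))$ of $(L,\Sigma)$, for $1\le i\le s$, such that $F$ is dense in $\prod_i\kappa_i((u))$.
\end{lem}

\begin{proof}
Given $\iota_1,\dots,\iota_{i-1}$, choose $f_j\in F$ such that $\iota_j(f_j)$ has a pole, and let $\iota_i$ be an expansion of $(L,\Sigma\cup\{f_1,\dots,f_{i-1}\})$. The resulting discrete valuations on $F$ are pairwise inequivalent, so the weak approximation theorem applies.
\end{proof}

\begin{prop}\label{prop expansions}
Fields of type {\rm(I)} or {\rm(II)} have enough expansions. Moreover, $\kappa$ can always be chosen to be finitely generated over $K$.
\end{prop}

\begin{proof}
In type (I), choose $x\in F$ with $\del x\ne0$, extend it to a transcendence basis $x,t_1,\dots,t_r$ of $F/K$, and set $A=K[x,t_1,\dots,t_r]$. In type (II), set $A=k[[x,t_1,\dots,t_r]]$. In both cases $A$ is regular and factorial.

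Given $(L,\Sigma)$, write $L=\Frac(A)[\theta]$ with $\theta$ integral over $A$. Let $f\in A[Z]$ be the minimal polynomial of $\theta$, of degree $m$. Choose $0\ne d\in A$ such that $A'=A[1/d][\theta]$ contains $\Sigma$, $f'(\theta)^{-1}$, $(\del x)^{\pm1}$ and all $\del t_j$. In type (II) we also require $t_1\mid d$. Then $A'$ is finite \'etale over $A[1/d]$. We have $\del A\subseteq A'$, and differentiating $f(\theta)=0$ shows that $\del A'\subseteq A'$. For $y\in A[1/d]$ we have
\begin{equation}\label{eq quotient}
A'/(\theta-y)=A[1/d]/(f(y)).
\end{equation}
Put $f_d(Z)=d^mf(Z/d)\in A[Z]$, so that $f_d(Z)\equiv Z^m \bmod d$. We claim that there is a height one prime $\mathfrak p$ of $A'$ such that $\del\mathfrak p\not\subseteq\mathfrak p$ and $\theta-y\in\mathfrak p$ for some $y\in A[1/d]$.

In type (I), let $z=1+dx^j$ with $j$ large. Then $f_d(z)$ is a non-constant polynomial congruent to $1$ modulo $d$, so it is not a unit of $A[1/d]$. By \eqref{eq quotient}, $\theta-z/d$ lies in a maximal ideal $\mathfrak m$ of $A'$. As $A'/\mathfrak m$ is finite over $K$, the ideal $\mathfrak m$ contains an irreducible polynomial $q\in K[x]$, and $\del q=q'(x)\del x\notin\mathfrak m$. So for $y=z/d$ or for $y=z/d+q$, we have $\theta-y\in\mathfrak m$ and $\del(\theta-y)\notin\mathfrak m$. Any prime $\mathfrak p\subseteq\mathfrak m$ that is minimal over $\theta-y$ is as claimed.

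In type (II), the elements $x-t_1^j$ with $j\geq1$ are pairwise non-associate primes of $A$. Let $z$ be one that does not divide $d$. Then $f_d(z)\equiv x^m\bmod t_1$. Hence $f_d(z)$ has a prime factor $p$, and by Weierstrass preparation we may take $p$ to be a distinguished polynomial in $x$. If $p$ divided $d$, it would divide $z^m$, contrary to the choice of $z$. By the uniqueness in Weierstrass division, $p$ does not divide $\del p/\del x$. Let $\mathfrak p=(p,\theta-z/d)$. By \eqref{eq quotient}, $A'/\mathfrak p=A[1/d]/(p)$. So $\mathfrak p$ is a prime lying over $pA$; it has height one, and $\del p=\del x\cdot\del p/\del x\notin\mathfrak p$. This proves the claim.

Let $\kappa$ be the residue field of the discrete valuation ring $\mathcal O=A'_{\mathfrak p}$. This ring is stable under $\del$. It is unramified over $A_{\mathfrak p\cap A}$, and by \eqref{eq quotient} it has the same residue field. Thus $\Frac(A)$, and hence $F$, is dense in $L$ for the valuation of $\mathcal O$. The Taylor map
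\[
\iota\colon\mathcal O\to\kappa[[u]],\qquad g\mapsto\sum_{j\geq0}\overline{\del^jg}\,\frac{u^j}{j!},
\]
is a differential ring homomorphism which induces the identity on residue fields. An element $g\in\mathfrak p$ with $\del g\notin\mathfrak p$ is a uniformizer of $\mathcal O$, and $\iota(g)$ has order one. Therefore $\iota$ identifies the completion of $L$ with $\kappa((u))$, and it is an expansion of $(L,\Sigma)$.

Finally, $\kappa$ is clearly finitely generated over $K$ in type (I). In type (II) it is finite over the subfield $k((t_1,\dots,t_r))$ of $K$.
\end{proof}

\section{Picard-Vessiot theory}\label{sec PV}

A \emph{Picard-Vessiot ring} over $F$ is a simple differential $F$-algebra with constants $K$ that is generated by the entries and the inverse determinant of a fundamental matrix of a linear differential system over $F$. Its differential automorphisms form a linear algebraic group over $K$, its \emph{differential Galois group}. We refer to \cite{Dyc} for this theory, and to \cite[Chapter~1]{vdPS} for the case of algebraically closed constants.

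Let $G\subseteq\GL_n$ be a linear algebraic group over $K$, with identity component $G^\circ$ and Lie algebra $\fg$. By a $G$-torsor we mean a right $G_F$-torsor $X$. A \emph{differential structure} on $X$ is an extension of $\del$ to $F[X]$ that commutes with the co-action $F[X]\to F[X]\otimes_KK[G]$, where $K[G]$ consists of constants. The spectrum of a Picard-Vessiot ring with group $G$ is a $G$-torsor with a differential structure. Conversely, if a differential structure makes $F[X]$ a simple differential ring with constants $K$, then $F[X]$ is a Picard-Vessiot ring with group $G$. See \cite[Section~1]{BHHW} for both facts.

A \emph{differential embedding problem} $(\pi\colon G\to H,R)$ consists of an epimorphism $\pi$ of linear algebraic groups over $K$ and a Picard-Vessiot ring $R/F$ with group $H$. We write $N=\ker\pi$ and $\fn=\Lie N$. A \emph{proper solution} is a Picard-Vessiot ring $S/F$ with group $G$, together with a differential $F$-embedding $R\hookrightarrow S$ such that $G$ acts on $R$ through $\pi$.

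\begin{Def}
A \emph{lift} of $\Spec R$ is a $G$-torsor $X$ together with an $F$-morphism $X\to\Spec R$ that is equivariant with respect to $\pi$. A $G$-torsor $X$ is \emph{regular} if the finite $F$-scheme $X/G^\circ$ is the spectrum of a field in which $K$ is algebraically closed.
\end{Def}

For a lift $X$, the map $R\to F[X]$ is injective, and we view it as an inclusion. A split problem has a lift, namely the torsor induced from $\Spec R$ along a section of $\pi$. The spectrum of a Picard-Vessiot ring is regular, because such a ring is a domain and its elements that are algebraic over $K$ are constants.

These notions can be expressed by cocycles. A point $\xi\in X(\bar F)$ defines a cocycle $z\colon\Gal_F\to G(\bar F)$ by $\sigma(\xi)=\xi z_\sigma$, and every continuous cocycle arises in this way. Lifts correspond to cocycles $z$ for which $\pi\circ z$ is a given cocycle of $\Spec R$. The torsor $X$ is regular if and only if $\Gal_{F\bar K}$ acts transitively on $(X/G^\circ)(\bar F)$. Since $\Gal_{F\bar K}$ acts trivially on $(G/G^\circ)(\bar F)=(G/G^\circ)(\bar K)$, we get:
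\begin{equation}\label{eq regular}
X\text{ is regular}\iff z\text{ induces a surjective homomorphism }\Gal_{F\bar K}\to(G/G^\circ)(\bar K).
\end{equation}

Now let $L/F$ be a finite Galois extension and let $\xi\in X(L)$. We identify $L[X]$ with $L[G]$ via $g\mapsto\xi g$, and we let $Z\in\GL_n(L[G])$ be the matrix of coordinate functions. A differential structure on $G_L$ differs from the one with $\del Z=0$ by a right invariant vector field. So it is given by $\del Z=BZ$ for a unique $B\in\fg\otimes_KL$, and every such $B$ occurs. In particular, a differential structure on $X$ is determined by an element of $\fg\otimes_KL$, which we call its \emph{matrix}. For algebraically closed $K$, the existence part of the next lemma is \cite[Proposition~1.8(b)]{BHHW}.

\begin{lem}\label{lem structures}
Let $X$ be a lift of $\Spec R$, and let $L$ and $\xi$ be as above. There are $B_0\in\fg\otimes_KL$ and an $L$-basis $b_1,\dots,b_m$ of $\fn\otimes_KL$ such that the differential structures on $X$ extending the derivation of $R$ correspond, via their matrices, to the elements of $B_0+Fb_1+\dots+Fb_m$.
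\end{lem}

\begin{proof}
The image of $\xi$ identifies $R\otimes_FL$ with $L[H]\subseteq L[G]$. The structure on $G_L$ with matrix $B$ restricts to the structure on $H_L$ with matrix $d\pi(B)$, and $d\pi$ is surjective with kernel $\fn$. So the set $\mathcal D$ of differential structures on $X_L$ that extend the derivation of $R\otimes_FL$ is non-empty. It is an affine space under the $L$-vector space $V\cong\fn\otimes_KL$ of $G$-invariant $(R\otimes_FL)$-linear derivations of $L[X]$.

The action of $\Gal(L/F)$ on the second factor of $L[X]=F[X]\otimes_FL$ commutes with the co-action and with the derivation of $R\otimes_FL$. Hence $\Gal(L/F)$ acts by conjugation on $\mathcal D$, and semilinearly on $V$. Its fixed points in $\mathcal D$ are the structures that come from $X$. Averaging an orbit gives a fixed point, and we let $B_0$ be its matrix. By Galois descent, $V$ has an $L$-basis $b_1,\dots,b_m$ that is an $F$-basis of the space of invariants.
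\end{proof}

The following proposition reduces the search for a proper solution to a question about subgroups of $N^\circ$.

\begin{prop}\label{prop criterion}
Let $X$ be a regular lift of $\Spec R$ with a differential structure that extends the derivation of $R$. Let $C\supseteq K$ be an algebraically closed field. Then there is a closed subgroup $M\subseteq N^\circ_C$ with the following properties.
\begin{enumerate}
\item[(a)] If $M=N^\circ_C$, then $F[X]$ is a proper solution.
\item[(b)] Let $\Omega$ be a Picard-Vessiot field over $C((u))$. Let $\varphi\colon F[X]\to\Omega$ be a differential $K$-algebra homomorphism with $\varphi(F)\subseteq C((u))$, viewed as a point of $X(\Omega)$. Suppose that each $\sigma\in\Aut^\del(\Omega/C((u)))$ satisfies $\sigma(\varphi)=\varphi c_\sigma$ with $c_\sigma\in N^\circ(C)$. Then $M$ contains an $N^\circ(C)$-conjugate of the group of all $c_\sigma$.
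\end{enumerate}
\end{prop}

\begin{proof}
By Hilbert's Theorem 90, $X$ is equivariantly isomorphic to a closed subvariety of $\GL_{n,F}$. Thus $F[X]=F[Y,\det(Y)^{-1}]$, where $G$ acts on the matrix $Y$ by right multiplication. The matrix $A=\del(Y)Y^{-1}$ is $G$-invariant, so its entries lie in $F$.

The ring $F\otimes_KC$ is a simple differential ring, its fraction field $F'$ has constants $C$, and $R'=R\otimes_FF'$ is a Picard-Vessiot ring over $F'$ with group $H_C$ (\cite[Proposition~2.3]{BHHP} and its proof). Let $S'$ be the quotient of $F'[X]$ by a maximal differential ideal, and let $Y'$ be the image of $Y$. Then $S'$ is a Picard-Vessiot ring for $\del y=Ay$ over $F'$. Let $G'\subseteq\GL_{n,C}$ be its differential Galois group with respect to $Y'$. The $G'$-torsor $X'=\Spec S'$ is contained in $X_{F'}$, so $G'\subseteq G_C$.

As $R'$ is simple, it embeds into $S'$. So $X'\to\Spec R'$ is dominant, and therefore $\pi(G')=H_C$. It follows that $N_C^\circ G'$ has finite index in $G_C$ and thus contains $G_C^\circ$. Next write $X/G^\circ=\Spec E$. Since $X$ is regular, $E\otimes_KC$ is a domain, and so its localization $E\otimes_FF'$ is a field. Hence $X'$ maps onto $X_{F'}/G^\circ$, which means that $G'$ meets every component of $G_C$. We conclude that
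\begin{equation}\label{eq product}
G_C=N_C^\circ\, G'.
\end{equation}
Define $M=G'\cap N_C^\circ$.

(a) If $M=N_C^\circ$, then $G'=G_C$ by \eqref{eq product}. So $X'=X_{F'}$, and $F'[X]$ is simple with constants $C$. By faithful flatness $F[X]$ is simple. Its constants lie in $F[X]\cap F'=F$, hence in $K$. Thus $F[X]$ is a Picard-Vessiot ring with group $G$, and it contains $R$ equivariantly.

(b) Since $F\otimes_KC$ is simple, $\varphi|_F$ extends to a $C$-linear differential embedding $F'\hookrightarrow C((u))$. The field $\Omega$ has constants $C$, so $F'[\varphi(Y),\det\varphi(Y)^{-1}]$ is a Picard-Vessiot ring for $\del y=Ay$ over $F'$ (\cite[Corollary~2.7]{Dyc}). By the uniqueness of Picard-Vessiot rings it is isomorphic to $S'$, with $Y'$ corresponding to $\varphi(Y)g$ for some $g\in\GL_n(C)$. Both $\varphi(Y)$ and $\varphi(Y)g$ are points of $X$, so $g\in G(C)$. Each $\sigma$ restricts to an automorphism of this ring that multiplies $\varphi(Y)g$ on the right by $g^{-1}c_\sigma g$. Hence $g^{-1}c_\sigma g\in G'(C)$. By \eqref{eq product}, we can write $g=\nu g'$ with $\nu\in N^\circ(C)$ and $g'\in G'(C)$. Then $\nu^{-1}c_\sigma\nu\in M(C)$ for all $\sigma$.
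\end{proof}

\section{Differential Galois groups over $C((u))$}\label{sec local}

We write $g[B]=gBg^{-1}+\del(g)g^{-1}$ for the gauge transform of a matrix $B$ by $g$. Thus $y$ solves $\del y=By$ if and only if $gy$ solves the equation with matrix $g[B]$. The following normal form is classical (see \cite{BV}); we include the proof since we need it over an arbitrary field.

\begin{lem}\label{lem normal form}
Let $G$ be a linear algebraic group over a field $\kappa$, and let $\rho\in\fg$ be such that no positive integer is an eigenvalue of $\ad\rho$. For every $B\in u^{-1}\rho+\fg\otimes\kappa[[u]]$ there is $g\in G(\kappa[[u]])$ with $g[B]=u^{-1}\rho$.
\end{lem}

\begin{proof}
Suppose $B\equiv u^{-1}\rho+u^{j-1}b\bmod u^j$, where $j\geq1$ and $b\in\fg$. For $\eta\in\fg$, the element $g_j=\exp(u^j\eta)$ lies in $G(\kappa[[u]])$, and
\[
g_j[B]\equiv u^{-1}\rho+u^{j-1}\bigl(b-(\ad\rho-j)\eta\bigr)\mod u^j.
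\]
Choose $\eta$ so that the second term vanishes, and proceed with $j+1$. The products $g_j\cdots g_1$ converge to the required $g$.
\end{proof}

In the rest of this section, $N$ is a connected linear algebraic group over an algebraically closed field $C_0$, and $\fn=\Lie N$. Let $C\supseteq C_0$ be algebraically closed and let $B\in\fn\otimes C((u))$. Give $C((u))[N]$ the differential structure with matrix $B$, and divide by a maximal differential ideal. This shows that $\del y=By$ has a fundamental matrix $y\in N(\Omega)$, where $\Omega$ is its Picard-Vessiot field over $C((u))$. We set
\[
\Gal(B)=\{y^{-1}\sigma(y)\mid\sigma\in\Aut^\del(\Omega/C((u)))\}.
\]
This is a closed subgroup of $N(C)$. Up to conjugation in $N(C)$, it is independent of $y$ and is unchanged under gauge transformation by $N(C((u)))$.

Let $U$ be the unipotent radical of $N$, with Lie algebra $\fu$. Choose a Levi decomposition $N=U\rtimes\Lambda$, a maximal torus $T\subseteq\Lambda$, a base $\Delta$ of the root system of $\Lambda$, and non-zero root vectors $e_\alpha\in\Lie\Lambda$. Let $P_0\supseteq UT$ be the Borel subgroup of $N$ determined by $\Delta$. Put
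\[
e_+=\sum_{\alpha\in\Delta}e_\alpha,\qquad e_-=\sum_\theta e_{-\theta},
\]
where $\theta$ runs over the highest roots of the irreducible components of the root system. (Both sums are zero if $\Lambda=T$.) The element $e_+$ is a regular nilpotent element of $\Lie\Lambda$, so it lies in a unique Borel subalgebra \cite{Ko}. Hence $P_0$ is the only Borel subgroup of $N$ whose Lie algebra contains $e_+$.

Since $C_0$ has infinite dimension over $\Q$, there is $h\in\Lie T$ such that $d\chi(h)\notin\Z$ for every non-trivial character $\chi$ of $T$. Finally, let $v_4,\dots,v_s$ be a basis of $\fu$, where $s=3+\dim U$. We define
\begin{equation}\label{eq polar}
Q_1=\frac{e_+}{u^2}+\frac{e_-}{u},\qquad Q_2=\frac hu,\qquad Q_3=\frac{e_+}{u},\qquad Q_i=\frac{v_i}{u}\quad(4\le i\le s).
\end{equation}
These polar parts are defined over $C_0$ and do not depend on $C$. In the proofs below we extend scalars to $C$ without changing the notation.

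\begin{lem}\label{lem local}
Let $B_i\in Q_i+\fn\otimes C[[u]]$ for $1\le i\le s$.
\begin{enumerate}
\item[(a)] $\Gal(B_1)$ is not contained in any proper parabolic subgroup of $N_C$.
\item[(b)] $\Gal(B_2)$ is conjugate to $T(C)$.
\item[(c)] $\Gal(B_3)$ is conjugate to $\exp(Ce_+)$, and $\Gal(B_i)$ is conjugate to $\exp(Cv_i)$ for $i\geq4$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $\Gal(B_1)$, computed with $y\in N(\Omega)$, lies in a proper parabolic subgroup $P$. Then the point $yP\in(N/P)(\Omega)$ is fixed by $\Aut^\del(\Omega/C((u)))$, so it is defined over $C((u))$. As $N/P$ is projective, it is a $C[[u]]$-point. As $N\to N/P$ is smooth, it lifts to some $g\in N(C[[u]])$. Now $g^{-1}y\in P(\Omega)$, and hence its logarithmic derivative $g^{-1}[B_1]$ lies in $\Lie P\otimes C((u))$. Write $g\equiv(1+u\eta)g_0\bmod u^2$, with $g_0\in N(C)$ and $\eta\in\fn$. Then
\[
u^2\,g^{-1}[B_1]\equiv g_0^{-1}\bigl(e_++u(e_-+[e_+,\eta])\bigr)g_0\mod u^2.
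\]
So the Lie algebra of $P'=g_0Pg_0^{-1}$ contains both $e_+$ and $e_-+[e_+,\eta]$.

A Borel subgroup of $P'$ containing $\exp(Ce_+)$ is a Borel subgroup of $N$, so it equals $P_0$. Thus $P'$ is a proper standard parabolic subgroup, and there is $\alpha\in\Delta$ such that no negative root of $P'$ involves $\alpha$. Let $\theta$ be the highest root of the component containing $\alpha$; it involves $\alpha$. We compare components of weight $-\theta$ in $\fn/\fu=\Lie\Lambda$. This component is zero for every element of $\Lie P'$. It is also zero for $[e_+,\eta]$, because $-\theta-\beta$ is neither zero nor a root for $\beta\in\Delta$. But it is non-zero for $e_-$, a contradiction.

(b) The eigenvalues of $\ad h$ have the form $d\chi(h)$, so by Lemma~\ref{lem normal form} we may assume $B_2=h/u$. We may then take $y\in T(\Omega)$, and so $\Gal(B_2)\subseteq T(C)$. Let $\chi$ be a character of $T$ that is trivial on $\Gal(B_2)$. Then $w=\chi(y)$ lies in $C((u))^\times$ and satisfies $\del w/w=d\chi(h)/u$. So $d\chi(h)$ is the order of $w$, which is an integer, and $\chi$ is trivial. Hence $\Gal(B_2)=T(C)$.

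(c) The residue $\rho$ of $B_i$ is nilpotent, so by Lemma~\ref{lem normal form} we may assume $B_i=\rho/u$. Then $y=\exp(\rho\log u)$ is a fundamental matrix. The differential automorphisms of $C((u))(\log u)$ over $C((u))$ are given by $\log u\mapsto\log u+c$ for $c\in C$, and the assertion follows.
\end{proof}

\begin{thm}\label{thm generation}
Let $B_i\in Q_i+\fn\otimes C[[u]]$ for $1\le i\le s$. If a closed subgroup $M\subseteq N_C$ contains an $N(C)$-conjugate of each $\Gal(B_i)$, then $M=N_C$.
\end{thm}

\begin{proof}
We first show that $MU=N$. We are free to replace $M$ by a conjugate, so by Lemma~\ref{lem local}(c) we may assume that $\exp(Ce_+)\subseteq M$. Let $P_1$ be a Borel subgroup of $(MU)^\circ$ containing $U\exp(Ce_+)$. It lies in a Borel subgroup of $N$, which must be $P_0$. By Lemma~\ref{lem local}(b), the maximal tori of $P_1$ are maximal tori of $P_0$. After a further conjugation by an element of $P_0$, we therefore have $UT\subseteq P_1\subseteq P_0$, and $\Lie P_1$ contains a $P_0$-conjugate of $e_+$. Modulo $\fu$, this conjugate has a non-zero component in every simple root space. Since $\Lie P_1$ contains $\fu$ and is $T$-stable, it contains $e_\alpha$ for all $\alpha\in\Delta$. Hence $P_1=P_0$. So $MU$ is parabolic, and $MU=N$ by Lemma~\ref{lem local}(a).

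Now let $W$ be the image of $\Lie M\cap\fu$ in $\fu/[\fu,\fu]$. It is stable under $M$, and $U$ acts trivially on $\fu/[\fu,\fu]$. So $W$ is stable under $MU=N$. By Lemma~\ref{lem local}(c), $W$ contains the image of a conjugate of each $v_i$, and therefore the image of $v_i$ itself. Thus the subalgebra $\Lie M\cap\fu$ maps onto $\fu/[\fu,\fu]$. As $\fu$ is nilpotent, this subalgebra is all of $\fu$. So $U\subseteq M$ and $M=N$.
\end{proof}

\section{Differential embedding problems}\label{sec EP}

We can now prove the main theorem. By Proposition~\ref{prop expansions}, it applies to all fields of type (I) or (II).

\begin{thm}\label{thm main}
Let $F$ be a differential field with enough expansions, let $(\pi\colon G\to H,R)$ be a differential embedding problem over $F$, and let $X$ be a lift of $\Spec R$. Then $X$ has a differential structure that makes $F[X]$ a proper solution if and only if $X$ is regular.
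\end{thm}

\begin{proof}
We saw in Section~\ref{sec PV} that the condition is necessary. Assume that $X$ is regular. Let $Q_1,\dots,Q_s$ be the polar parts \eqref{eq polar} for the group $N^\circ_{\bar K}$. They are defined over a finite extension $K_1$ of $K$. Choose a finite Galois extension $L/F$ that contains $K_1$ and for which there is a point $\xi\in X(L)$. Let $B_0,b_1,\dots,b_m$ be as in Lemma~\ref{lem structures}, and let $\Sigma$ be the set of entries of $B_0$.

By Lemma~\ref{lem approx}, there are expansions $\iota_i\colon L\hookrightarrow\kappa_i((u))$ of $(L,\Sigma)$, for $1\le i\le s$, such that $F$ is dense in $\prod_i\kappa_i((u))$. Each $\kappa_i$ is an extension of $K_1$ via $\iota_i$. We embed all $\kappa_i$ over $K_1$ into an algebraically closed field $C\supseteq\bar K$.

The matrix $\iota_i(B_0)$ has no pole. So Lemma~\ref{lem normal form}, with $\rho=0$, gives $g_i\in G(\kappa_i[[u]])$ such that $g_i[\iota_i(B_0)]=0$. For $B=B_0+\sum_jf_jb_j$ with $f_j\in F$, we then have
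\[
B_i:=g_i[\iota_i(B)]=\sum_{j=1}^m\iota_i(f_j)\cdot g_i\,\iota_i(b_j)\,g_i^{-1}\qquad(1\le i\le s).
\]
Since $N$ is normal in $G$, the elements $g_i\iota_i(b_j)g_i^{-1}$, for fixed $i$, form a basis of $\fn\otimes_K\kappa_i((u))$. The set $Q_i+\fn\otimes_K\kappa_i[[u]]$ is open in this vector space. By density, we can choose $f_1,\dots,f_m\in F$ such that
\[
B_i\in Q_i+\fn\otimes_K\kappa_i[[u]]\qquad\text{for all }1\le i\le s.
\]
Give $X$ the differential structure with matrix $B$. It extends the derivation of $R$. Let $M\subseteq N_C^\circ$ be the subgroup provided by Proposition~\ref{prop criterion}.

Let $\Omega_i$ be the Picard-Vessiot field of $\del y=B_iy$ over $C((u))$, with fundamental matrix $y_i\in N^\circ(\Omega_i)$. Then $g_i^{-1}y_i\in G(\Omega_i)$ is a fundamental matrix for $\del y=\iota_i(B)y$. So there is a differential homomorphism $L[X]=L[G]\to\Omega_i$ that extends $\iota_i$ and maps $Z$ to $g_i^{-1}y_i$. Let $\varphi_i$ be its restriction to $F[X]$; as a point of $X(\Omega_i)$, it is $\iota_i(\xi)g_i^{-1}y_i$. Every $\sigma\in\Aut^\del(\Omega_i/C((u)))$ fixes $\iota_i(\xi)$ and $g_i$, and so
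\[
\sigma(\varphi_i)=\varphi_i\cdot y_i^{-1}\sigma(y_i).
\]
By Proposition~\ref{prop criterion}(b), $M$ contains an $N^\circ(C)$-conjugate of $\Gal(B_i)$ for each $i$. Theorem~\ref{thm generation} gives $M=N_C^\circ$, and $F[X]$ is a proper solution by Proposition~\ref{prop criterion}(a).
\end{proof}

\begin{cor}\label{cor connected}
Let $F$ be a differential field with enough expansions.
\begin{enumerate}
\item[(a)] A differential embedding problem $(G\to H,R)$ whose kernel lies in $G^\circ$ has a proper solution if and only if $\Spec R$ has a lift.
\item[(b)] Every split differential embedding problem with connected kernel has a proper solution.
\item[(c)] If $G$ is a connected linear algebraic group over $K$, then every $G$-torsor over $F$ is the spectrum of a Picard-Vessiot ring with group $G$.
\end{enumerate}
\end{cor}

\begin{proof}
In (a) we have $G/G^\circ\cong H/H^\circ$. Since $\Spec R$ is regular, \eqref{eq regular} shows that every lift is regular. All three assertions now follow from Theorem~\ref{thm main}, the last one by taking $H=1$.
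\end{proof}

\begin{rem}
Lifts need not exist, even when all the groups are connected. Let $F=\R(x)$, and let $X$ be the non-trivial $\PGL_2$-torsor over $F$ given by Hamilton's quaternions. By Corollary~\ref{cor connected}(c), $X=\Spec R$ for a Picard-Vessiot ring $R$. As $H^1(F,\GL_2)$ is trivial, the problem $(\GL_2\to\PGL_2,R)$ has no proper solution.
\end{rem}

\section{Finite embedding problems and large fields}\label{sec finite}

Let $F/K$ be any field extension such that $K$ is algebraically closed in $F$. A \emph{finite split embedding problem} $(\Phi\rtimes\Gamma,L)$ over $F$ consists of a finite Galois extension $L/F$ and an action of $\Gamma=\Gal(L/F)$ on a finite group $\Phi$. A \emph{$K$-regular solution} (or simply a regular solution) is a continuous homomorphism $\psi\colon\Gal_F\to\Phi\rtimes\Gamma$ that lifts the restriction map to $\Gamma$ and satisfies $\psi(\Gal_{L\bar K})=\Phi$. Equivalently, the lift $\psi$ is surjective and the fixed field $E$ of its kernel satisfies $E\cap\bar K=L\cap\bar K$.

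We will use the following theorem of Pop \cite{Pop96}; see also \cite{HJ}, \cite[Theorem~4.3]{HS}, and \cite[Theorem~3.4]{Harb} with the remarks after it.

\begin{thm}[Pop]\label{thm Pop}
Let $F$ be the function field of a geometrically integral curve over a large field $K$. Then every finite split embedding problem over $F$ has a $K$-regular solution.
\end{thm}

From now on, $F$ is again a differential field with constants $K$.

\begin{prop}\label{prop regular lift}
Suppose that every finite split embedding problem over $F$ has a $K$-regular solution. Let $(\pi\colon G\to H,R)$ be a differential embedding problem over $F$. If $\Spec R$ has a lift, then it has a regular lift.
\end{prop}

\begin{proof}
Let $z\colon\Gal_F\to G(\bar F)$ be a cocycle of a lift. The twisted action $\sigma*\nu=z_\sigma\sigma(\nu)z_\sigma^{-1}$ on $N(\bar F)$ defines an $F$-form of $N$. Every algebraic group over $F$ has a finite $F$-subgroup that surjects onto its group of components (Borel and Serre; see \cite[Theorem~1.1]{Br}). So there is a finite subgroup $\Phi\subseteq N(\bar F)$ that is stable under the twisted action and meets every component of $N_{\bar F}$.

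Choose a finite Galois extension $L/F$, with group $\Gamma$, such that $z$ is trivial on $\Gal_L$ and $\Gal_L$ acts trivially on $\Phi$. Let $\sigma\mapsto(c_\sigma,\sigma|_L)$ be a $K$-regular solution of $(\Phi\rtimes\Gamma,L)$. Then $c_{\sigma\tau}=c_\sigma\,(\sigma*c_\tau)$. Hence $z'_\sigma=c_\sigma z_\sigma$ is a cocycle with values in $G(\bar F)$. As $\pi\circ z'=\pi\circ z$, it defines a lift $X'$ of $\Spec R$.

Let $I\subseteq(G/G^\circ)(\bar K)$ be the image of $\Gal_{F\bar K}$ under $z'$. This subgroup maps onto $(H/H^\circ)(\bar K)$ because $\Spec R$ is regular. On $\Gal_{L\bar K}$ we have $z'=c$, so $I$ contains the image of $\Phi$. That is the image of $N$, which is the kernel of $G/G^\circ\to H/H^\circ$. Hence $I=(G/G^\circ)(\bar K)$, and $X'$ is regular by \eqref{eq regular}.
\end{proof}

For fields of type (II), we obtain regular solutions by specialization. The point of the next lemma is that this can be done without enlarging the field of constants.

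\begin{lem}\label{lem specialization}
Let $F$ be of type {\rm(I)} or {\rm(II)}, let $(\Phi\rtimes\Gamma,L)$ be a finite split embedding problem over $F$, and let $w$ be an indeterminate. If the problem $(\Phi\rtimes\Gamma,L(w))$ over $F(w)$ has an $F$-regular solution, then the given problem has a $K$-regular solution.
\end{lem}

\begin{proof}
The field $F$ is Hilbertian. In type (I) this is classical, and in type (II) it follows from Weissauer's theorem; see \cite[Chapters~12, 13 and~15]{FJ}.

Let $E/F(w)$ be the field of an $F$-regular solution, and let $f(w,Z)\in F[w,Z]$ be the minimal polynomial of a primitive element that is integral over $F[w]$. Choose $a_0\in F$ such that $f(a_0,Z)$ is separable. By Proposition~\ref{prop expansions}, its splitting field has an expansion into some $\kappa((u))$ with $\kappa/K$ finitely generated. Give $F$ the induced valuation. By Hensel's lemma, there is a neighborhood $W$ of $a_0$ in $F$ such that $f(a,Z)$ splits into linear factors over $\kappa((u))$ for all $a\in W$. The algebraic closure of $K$ in $\kappa((u))$ lies in $\kappa$, so it is finite over $K$. Let $K'\subseteq\bar K$ be a finite Galois extension of $K$ into which it embeds.

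Since $E\cap\bar F=L$, we have $[EK':LK'(w)]=|\Phi|$. There is a Hilbert set $\mathcal H\subseteq F$ such that, for $a\in\mathcal H$, the polynomial $f(a,Z)$ is separable and the specialization $w\mapsto a$ preserves the Galois group of $EK'/F(w)$. For such $a$, the splitting field $E_a$ of $f(a,Z)$ contains $L$, has group $\Phi\rtimes\Gamma$ compatibly with the restriction to $L$, and satisfies $E_a\cap LK'=L$.

The set $\mathcal H$ meets $W$. Indeed, choose $c\in F^\times$ such that $a_0+cb\in W$ for all $b\in F$ of non-negative valuation. Fractional linear substitutions preserve irreducibility, so there is $b\in F^\times$ for which $a_0+cb$ and $a_0+c/b$ both lie in $\mathcal H$. One of these two elements lies in $W$.

For $a\in\mathcal H\cap W$, the field $E_a$ embeds into $\kappa((u))$ over $F$. Hence $E_a\cap\bar K\subseteq K'$, and so $E_a\cap\bar K\subseteq E_a\cap LK'=L$. Thus $E_a$ gives a $K$-regular solution.
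\end{proof}

\begin{thm}\label{thm large}
Let $F$ be the function field of a geometrically integral curve over a large field $K$, with a non-zero $K$-derivation, or let $F$ be of type {\rm(II)}. A differential embedding problem $(G\to H,R)$ over $F$ has a proper solution if and only if $\Spec R$ has a lift. In particular, every split differential embedding problem over $F$ has a proper solution.
\end{thm}

\begin{proof}
In the first case, $F$ is of type (I) with constants $K$. By Theorem~\ref{thm main} and Proposition~\ref{prop regular lift}, it is enough to show that every finite split embedding problem over $F$ has a $K$-regular solution. In the first case this is Theorem~\ref{thm Pop}.

In type (II), the field $F$ is itself large. Namely, the fraction field of a domain that is henselian with respect to a non-zero ideal is large \cite[Theorem~1.1]{Pop10}, and so is every algebraic extension of a large field \cite[Proposition~1.2]{Pop96}. Now apply Theorem~\ref{thm Pop} to $F(w)/F$, and then Lemma~\ref{lem specialization}.
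\end{proof}

For the inverse problem, there is no need to restrict to curves.

\begin{cor}
If $F$ is of type {\rm(I)} and $K$ is large, then every linear algebraic group $G$ over $K$ is a differential Galois group over $F$.
\end{cor}

\begin{proof}
By \cite[Theorem~1.1]{Br}, there is a finite $\Gal_K$-stable subgroup $\Phi\subseteq G(\bar K)$ that meets every component. Let $\Gal_K$ act on it through a finite quotient $\Gamma=\Gal(K'/K)=\Gal(FK'/F)$. By Theorem~\ref{thm Pop}, the problem $(\Phi\rtimes\Gamma,K'(w))$ over $K(w)$ has a $K$-regular solution. Its base change to $F(w)$ is $F$-regular. Lemma~\ref{lem specialization} then yields a cocycle $\Gal_F\to\Phi\subseteq G(\bar F)$ that maps $\Gal_{F\bar K}$ onto $\Phi$. The corresponding $G$-torsor is regular by \eqref{eq regular}, and Theorem~\ref{thm main} applies with $H=1$.
\end{proof}

Over a rational function field, the hypothesis on finite embedding problems is also necessary.

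\begin{thm}\label{thm equiv}
Let $K$ be any field of characteristic zero, and let $F=K(x)$ with $\del=d/dx$. The following are equivalent.
\begin{enumerate}
\item[(a)] Every finite split embedding problem over $F$ has a $K$-regular solution.
\item[(b)] Every differential embedding problem $(G\to H,R)$ over $F$ for which $\Spec R$ has a lift has a proper solution.
\item[(c)] Every split differential embedding problem over $F$ has a proper solution.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{prop regular lift} and Theorem~\ref{thm main} show that (a) implies (b). Clearly (b) implies (c).

Assume (c), and let $(\Phi\rtimes\Gamma,L)$ be a finite split embedding problem. Choose $\alpha\in K$ such that $L/F$ is unramified at $x=\alpha$, and embed $L\bar K$ into $\bar K((x-\alpha))$ over $\bar K(x)$. The action of $\Gal_K$ on coefficients preserves $L$. It defines a continuous homomorphism $\lambda\colon\Gal_K\to\Gamma$ such that $\lambda(\tau)$ and $\tau$ agree on $L\cap\bar K$. Let $\Gamma_0=\Gal(L/(L\cap\bar K)(x))$; this normal subgroup of $\Gamma$ is the image of $\Gal_{F\bar K}$. Let $\tau\in\Gal_K$ act on $\Phi\rtimes\Gamma_0$ and on $\Gamma_0$ as conjugation by $\lambda(\tau)$. This defines a split epimorphism $G\to H$ of finite groups over $K$, with $G(\bar K)=\Phi\rtimes\Gamma_0$ and $H(\bar K)=\Gamma_0$.

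For $\sigma\in\Gal_F$ write $\bar\sigma=\sigma|_{\bar K}$. Then $z_\sigma=\sigma|_L\cdot\lambda(\bar\sigma)^{-1}$ is a cocycle with values in $H(\bar K)$. Its torsor is regular by \eqref{eq regular}, so by Theorem~\ref{thm main} it is the spectrum of a Picard-Vessiot ring $R$ with group $H$. By (c), the problem $(G\to H,R)$ has a proper solution. Its spectrum is a regular lift, so there is a cocycle $z'\colon\Gal_F\to G(\bar K)$ that lifts $z$ and maps $\Gal_{F\bar K}$ onto $G(\bar K)$.

Now $\psi(\sigma)=z'_\sigma\lambda(\bar\sigma)$ defines a homomorphism $\Gal_F\to\Phi\rtimes\Gamma$ that lifts the restriction map. It maps $\Gal_{F\bar K}$ onto $\Phi\rtimes\Gamma_0$, and the preimage of $\Phi$ in $\Gal_{F\bar K}$ is $\Gal_{L\bar K}$. So $\psi$ is a $K$-regular solution.
\end{proof}

\begin{rem}\label{rem DD}
D\`ebes and Deschamps \cite{DD} conjectured that for every field $K$, every finite split embedding problem over $K$ acquires a $K$-regular solution over $K(x)$. For a given $K$, this is a special case of Theorem~\ref{thm equiv}(a). Conversely, by Lemma~\ref{lem specialization}, the conjecture for the field $K(x)$ implies (a) for $K$. So the conjecture holds for all fields of characteristic zero if and only if (c) holds for all of them. In that case, Lemma~\ref{lem specialization} shows that the conclusion of Theorem~\ref{thm large} holds for every field of type (I). The conjecture is not settled here.
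\end{rem}

\begin{rem}
Let $F$ be a one-variable function field over an algebraically closed field, with a non-zero derivation over that field. Then $F$ has cohomological dimension one, and $H^1(F,G)\to H^1(F,H)$ is surjective for every epimorphism $G\to H$, by a theorem of Springer \cite[III.2.4]{Se}. So by Theorem~\ref{thm large}, every differential embedding problem over $F$ has a proper solution. This gives a different proof of \cite[Theorem~A]{FW}, the result from which Feng and Wibmer deduce Matzat's conjecture.
\end{rem}

\end{document}
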